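\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm\'et}}

\title[Continuation beyond unipotent connections]
{Coleman's analytic continuation beyond unipotent connections}
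\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper extends $p$-adic analytic continuation along Frobenius to non-unipotent connections on smooth projective varieties with good reduction.
For logarithmic connections with numerically flat reduction, we construct a parallel transport along \'etale paths of the special fibre.
Near the trivial connection, and uniformly in the rank, we extract from it a transport which depends on no path.
This transport sums the generating series of Coleman's iterated integrals, which therefore grow at most exponentially with their length.
We also prove a converse: a curve of genus at least two has potentially good reduction if and only if the iterated integrals of its holomorphic forms have such growth.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Fix a prime $p$. Over $\C$, a solution of $dG=\Theta G$ is continued from $x$ to $y$ by Chen's series
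\begin{equation}\label{eq:Chen}
\sum_{n\geq0}\int_x^y\Theta^n=1+\int_x^y\Theta+\int_x^y\Theta\Theta+\cdots,
\end{equation}
which always converges. Coleman's theory \cite{Co82,Bes} gives a $p$-adic meaning to each term but not to the sum, and so it is confined to unipotent connections.
Furusho \cite{F22} took a step beyond this: his $p$-adic hypergeometric function is an entry of \eqref{eq:Chen} for a system of rank two on $\PP^1\setminus\{0,1,\infty\}$.
Its convergence rests on bounds of Chatzistamatiou \cite{Ch}, who treats the projective line and elliptic curves.
Here we construct such a continuation in all dimensions and ranks in the case of good reduction. For complete curves of genus at least two, we show that good reduction is exactly what makes \eqref{eq:Chen} converge.

Let $K$ be a finite extension of $\Q_p$, with ring of integers $O$, uniformizer $\pi$, residue field $k=\F_q$ and ramification index $e$. We normalize $v(p)=1$ and $|p|=p^{-1}$. Let $\breve O$ be the completed maximal unramified extension of $O$.
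Let $X$ be a smooth projective $O$-scheme with geometrically connected fibres of dimension $d\geq1$, and $D$ a relative strict normal crossings divisor, possibly empty. Put $U=X\setminus D$, $X_0=X\otimes k$ and $\bar X=X\otimes\bar k$.
In this introduction a {\it connection} is a vector bundle on $X$ with an integrable connection having logarithmic poles along $D$.
A bundle on $X_0$ is {\it numerically flat} if it and its dual are nef; trivial bundles are examples.

\begin{thm}\label{thm:A}
Assume that $e<p-1$. Let $E$ be a connection whose underlying bundle is numerically flat on $X_0$, and let $x,y\in U(O)$.
Every \'etale path $\gamma$ on $\bar X$ between the reductions of $x$ and $y$ defines a canonical isomorphism
$$T_\gamma: E_x\otimes\breve O\longrightarrow E_y\otimes\breve O$$
with the following properties.

(1). It is continuous in $\gamma$, and compatible with composition of paths, horizontal morphisms, tensor products and pull-back.

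(2). If $x$ and $y$ lie in one residue disk and $\gamma$ is trivial, it is given by the power series solutions of the connection.

(3). For the $q$-power Frobenius $F$ of $X_0$ we have $T_\gamma(F^*E)=T_{F\gamma}(E)$.
\end{thm}

No unipotence, Frobenius structure or condition on the exponents is assumed. The paths lie on the {\it complete} special fibre, so for $X=\PP^1$ there is only one.
In general $T_\gamma$ depends on $\gamma$ and is not Coleman's transport, even for unipotent $E$. Our main result removes the path.

\begin{thm}\label{thm:B}
For arbitrary $K$ there is an integer $c$, depending only on $X$, such that the following hold for all $x,y\in U(O)$.

(1). Every connection $E$, of any rank, which is trivial modulo $p^c$ has a canonical isomorphism $T_{xy}:E_x\to E_y$. These isomorphisms have the compatibilities listed in Theorem \ref{thm:A}, with no reference to a path.

(2). If moreover $E$ is unipotent, then $T_{xy}$ is the transport of Coleman and Besser.

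(3). Let $\Theta$ be a square matrix of forms in $H^0(X,\Omega^1(\log D))$ with $d\Theta=\Theta\wedge\Theta=0$. Then
$$v\Bigl(\int_x^y\Theta^n\Bigr)\geq-cn\qquad\text{and}\qquad T_{xy}(d-s\Theta)=\sum_{n\geq0}s^n\int_x^y\Theta^n\quad(s\in p^c\pi O).$$
In particular, on a curve, $|\int_x^y\omega_1\cdots\omega_n|\leq p^{cn}$ for all $\omega_i\in H^0(X,\Omega^1(\log D))$.

(4). If $e<p-1$ and $H^1_\et(\bar X,\Z/p)=0$, then in (3) we have
$v(\int_x^y\Theta^n)\geq n\bigl(\frac1e-\frac1{p-1}\bigr)$, and \eqref{eq:Chen} converges to $T_\gamma(d-\Theta)$ for every $\gamma$.
\end{thm}

Both theorems are proved in a wider form, which allows tangential base points and families of connections. The condition $e<p-1$ in Theorem \ref{thm:A} is then replaced by a convergence condition on $E$.

Iterated integrals also exist on curves with bad reduction, where they are taken along paths in the Berkovich space \cite{Ber,KzL}. There the exponential bound always fails.

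\begin{thm}\label{thm:C}
Let $Y$ be a smooth projective geometrically connected curve of genus $g\geq2$ over $K$, and $\omega_1,\dots,\omega_g$ a basis of $H^0(Y,\Omega^1)$. The following are equivalent.

(1). $Y$ has potentially good reduction.

(2). For all $x,y\in Y(\bar K)$ and every path from $x$ to $y$, there is $C>0$ such that
$|\int_x^y\omega_{i_1}\cdots\omega_{i_n}|\leq C^n$ for all $n\geq1$ and all $i_1,\dots,i_n$.
\end{thm}

The argument has four steps.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item In \S\ref{sub:etale} we evaluate a connection on the Witt vectors of the perfection of $X_0$. The poles disappear, and the resulting bundle is trivialized by \'etale covers. This gives $T_\gamma$.
\item In \S\ref{sub:small} we diagonalize Frobenius on the space of pro-$p$ paths. Its eigenvalues are $p$-adic units, so small divisors appear. We control them by linear forms in $p$-adic logarithms.
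\item In \S\ref{sub:can} we define $T_{xy}$ as the constant term of the sequence $(T_{F^n\gamma})_n$.
\item In \S\ref{sub:annulus} and \S\ref{sub:criterion} we show that every node of a stable reduction forces superexponential growth.
\end{enumerate}

Several ideas come from earlier work. Theorem \ref{thm:A} is a de Rham counterpart of the transport of Deninger and Werner \cite{DW}, which concerns bundles without connection and paths on the generic fibre. Its d\'evissage follows them and Lange and Stuhler \cite{LS}. Crystals are evaluated on the Witt vectors of a perfection in \cite{Ka79}, and Frobenius pull-back is used to trivialize them in \cite{ES}.
Litt \cite{L} and Kadets and Litt \cite{KdL} applied linear forms in logarithms and Siegel's method \cite{Si} to Frobenius on $\ell$-adic group rings with $\ell\neq p$. Step (ii) carries their idea over to the $p$-part of the fundamental group of the special fibre.
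The criteria for good reduction of Oda \cite{O} and of Andreatta, Iovita and Kim \cite{AIK} use the Galois action on the fundamental group, whereas Theorem \ref{thm:C} uses only the size of integrals of holomorphic forms.

\section{Unipotent case}
This section sets up Taylor isomorphisms and Frobenius pull-back, and recalls the Frobenius-invariant path.

\subsection{Connections and Taylor isomorphisms}
A {\it chart} is an affine open $\operatorname{Spf}R$ of the $\pi$-adic completion of $X$, with \'etale coordinates $t_1,\dots,t_d$, such that each component of $D$ meeting it is cut out by one $t_i$ and the other $t_i$ are units. Charts cover $X_0$.
A {\it base point} is a point $x\in X(O)$ together with a chart in which every $t_i(x)$ is $0$ or $1$. Each point of $U(O)$ is a base point for a suitable chart. The base points lying on $D$ are tangential.

A {\it coefficient ring} is a complete noetherian local flat $O$-algebra $(\Lambda,\mm)$ with finite residue field. Examples are $O_L$ and $O_L[[s]]$ for a finite extension $L/K$.
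A {\it $\Lambda$-connection} is a vector bundle $E$ on the formal scheme $X\widehat\otimes\Lambda$, with an integrable logarithmic connection $\nabla$ on $E[1/p]$ relative to $\Lambda$.
It is {\it trivial modulo $p^c$} if $\nabla$ preserves $E$ and $E/p^c$ has a global horizontal basis.

On a chart put $R_\Lambda=R\widehat\otimes\Lambda$, $\nabla_i=\nabla(t_i\partial/\partial t_i)$ and $\nabla^{[n]}=\prod_i\binom{\nabla_i}{n_i}$ for $n\in\Z_{\geq0}^d$.
The formal parallel transport from $t(1+z)$ to $t$ is the Taylor series $\sum_n\nabla^{[n]}z^n$.

\begin{defn}
A $\Lambda$-connection $E$ is {\it $\pi$-convergent} if, on every chart, the operators $\pi^{|n|}\nabla^{[n]}$ with $n\neq0$ map $E$ into $\mm E$ and tend to zero $\mm$-adically.
It is {\it admissible} if in addition $E/\mm E$ is numerically flat.
\end{defn}

By the Leibniz rule, $\pi$-convergence can be tested on a basis. It then says that the matrix of the Taylor series, at $z=\pi u$, is a restricted power series in $u$ congruent to $1$ modulo $\mm$. A change of chart replaces each $z_i$ by a series in $R[[z]]$ without constant term. Hence the condition does not depend on the coordinates.

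Let $A$ be a $\pi$-adically complete flat $O$-algebra. We call $f,f':R\to A$ {\it congruent} if $f\equiv f'\bmod\pi$, the $f(t_i)$ are not zero divisors, and $f'(t_i)=f(t_i)(1+\pi u_i)$ with $u_i\in A$. For $\pi$-convergent $E$ we then have an isomorphism of $A\widehat\otimes\Lambda$-modules
\begin{equation}\label{eq:eps}
\epsilon_{f,f'}:f'^*E\to f^*E,\qquad f'^*s\mapsto\sum_nf^*(\pi^{|n|}\nabla^{[n]}s)\,u^n,
\end{equation}
which is the identity modulo $\mm$. It is independent of the coordinates, functorial in $A$, and satisfies $\epsilon_{f,f'}\epsilon_{f',f''}=\epsilon_{f,f''}$.
Indeed these are identities between restricted power series, and they hold formally for every integrable connection (cf.\ \cite[\S6]{Kt}).

From now on, $a\geq0$ is the least integer with $p^a(p-1)>e$, and
$$\eta=\frac1e-\frac1{p^a(p-1)}>0.$$

\begin{lem}\label{lem:Taylor}
Let $\Lambda$ be an $O_L$-algebra and let $\lambda\in L^\times$ satisfy $v(\lambda)>a-\eta$. Suppose that $E$ has local bases in which the matrices of the $\nabla_i$ have entries in $\lambda R_\Lambda$.
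Then $E$ is $\pi$-convergent. In these bases, \eqref{eq:eps} is the identity modulo the elements of $O_L$ of valuation at least $v(\lambda)-a+\eta$.
\end{lem}

\begin{proof}
Let $A_i$ be the matrix of $\nabla_i$ and $M(z)$ that of the Taylor series. Then
$$(1+z_i)\,\partial M/\partial z_i=M\cdot A_i(t(1+z)),$$
and $A_i(t(1+z))$ has entries in $\lambda R_\Lambda[[z]]$. By Euler's identity, the homogeneous parts $M_N$ of $M$ satisfy
$NM_N=\lambda\sum_{N'<N}M_{N'}B_{N-N'}$ with integral matrices $B_j$.
Hence, for $N\geq1$, $M_N$ is a sum of integral matrices multiplied by numbers $\lambda^j/(N_1\cdots N_j)$, where $0<N_1<\dots<N_j=N$. Now
$$v(N_1\cdots N_j)\leq\sum_{i\geq1}\min\Bigl(j,\frac N{p^i}\Bigr)\leq ja+\frac N{p^a(p-1)}.$$
So $\pi^N\lambda^j/(N_1\cdots N_j)$ has valuation at least $j(v(\lambda)-a+\eta)+(N-j)\eta$. This is at least $v(\lambda)-a+\eta$, and it tends to infinity with $N$.
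\end{proof}

If $e<p-1$, then $a=0$ and we may take $\lambda=1$. So the connections of Theorem \ref{thm:A} are admissible.

Let $h:(X',D')\to(X,D)$ be a morphism with $h^{-1}(D)\subset D'$. Locally $h^*t_i$ is a unit times a monomial. Composition with $h^*$ therefore preserves congruence, and $h^*$ preserves $\pi$-convergence and admissibility.

Each chart carries a unique $O$-linear lift $\varphi$ of $F$ with $\varphi(t_i)=t_i^q$. The lifts attached to two charts are congruent on their intersection. Thus \eqref{eq:eps} glues the connections $\varphi^*E$ to a connection $F^*E$, which is admissible if $E$ is.
A base point $x$ is fixed by the lift attached to its chart, so $(F^*E)_x=E_x$.

\subsection{Review on the Frobenius-invariant path}
A logarithmic connection on $X_K$ is {\it unipotent} if it is a successive extension of trivial ones.

\begin{lem}\label{lem:model}
For every $c\geq1$, a unipotent connection $V$ is of the form $E[1/p]$ with $E$ an $O$-connection which is trivial modulo $p^c$.
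\end{lem}

\begin{proof}
By induction, $V$ is an extension of $(\OO,d)$ by $E'[1/p]$ with $E'$ trivial modulo $p^c$. Its class lies in $H^1_\dR(E')[1/p]$. Multiplying the class by a power of $p$ does not change $V$ up to isomorphism. We may therefore assume that it comes from $p^cH^1_\dR(E')$. The corresponding extension splits modulo $p^c$.
\end{proof}

Unipotent connections are equivalent to unipotent overconvergent isocrystals on $U\otimes k$, and the above $F^*$ induces their Frobenius pull-back (cf.\ \cite[\S\S11--13]{De}, \cite{CLS}).

\begin{prop}[\cite{Bes}; \cite{BF} for tangential base points]\label{prop:Besser}
For base points $x,y$ there is a unique family of isomorphisms $V_x\to V_y$, for $V$ unipotent, which is natural in $V$, is compatible with tensor products, and takes the same value on $V$ and on $F^*V$.
\end{prop}

This is the {\it Coleman--Besser transport}. For $\Theta$ as in Theorem \ref{thm:B}, the iterated integrals $G_n(y)=\int_x^y\Theta^n$ are the Coleman functions with $G_0=1$, $dG_n=\Theta G_{n-1}$ and $G_n(x)=0$ for $n\geq1$. Equivalently, $\sum_{n<N}s^nG_n(y)$ is the transport of the unipotent connection $d-s\Theta$ with coefficients in $K[s]/(s^N)$.

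\section{Non-unipotent case}
We construct $T_\gamma$, remove its dependence on $\gamma$, and then turn to bad reduction.

\subsection{Transport along \'etale paths}\label{sub:etale}
This subsection proves Theorem \ref{thm:A}, for any $K$ and any admissible $\Lambda$-connection $E$.

For a perfect $k$-algebra $B$ put $W_O(B)=W(B)\otimes_{W(k)}O$. This is a $\pi$-adically complete flat $O$-algebra with reduction $B$. We write $\WW$ for the Zariski sheaf $W_O(\OO^\perf)$ on $X_0$, or on any finite \'etale cover of $\bar X$.

Since the coordinates of a chart are \'etale, there is a unique lift
$$j:R\to W_O\bigl((R/\pi)^\perf\bigr)$$
of the natural map with $j(t_i)=[t_i]$, the Teichm\"uller representative. It satisfies $j\varphi=Fj$.
The maps $j,j'$ of two charts are congruent on their intersection. Indeed, if $t_i=wt'_l$ with $w$ a unit, then $j'(t_i)=j(t_i)\cdot j'(w)/[w]$ and $j'(w)/[w]\equiv1\bmod\pi$. The same holds if $t_i=w$ is itself a unit.

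\begin{defn}
The {\it Witt bundle} $E^\flat$ is the locally free $\WW\widehat\otimes\Lambda$-module on $X_0$ obtained by gluing the modules $j^*E$ along the isomorphisms $\epsilon_{j,j'}$.
\end{defn}

It is defined on all of $X_0$, including $D$. By construction $E^\flat/\mm$ is the pull-back of $E/\mm E$ to the perfection.
For a base point $x$, the composite of $j$ with evaluation at the reduction of $x$ is $x$ itself. So the fibre of $E^\flat$ there is $E_x$. For $x\in U(O)$ this identification is independent of the chart, because the $u_i$ in \eqref{eq:eps} vanish at $x$.

The formation of $E^\flat$ commutes with horizontal morphisms, tensor products and change of $\Lambda$. It also commutes with pull-back by $h$ and by $F$. For $h$, this is because $jh^*$ and $W_O(h^*)j$ are congruent. For $F$, it follows from $j\varphi=Fj$. In both cases the cocycle relation makes the local isomorphisms glue.

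Let $\Lambda'$ be an artinian quotient of $\Lambda$. The sheaf $\WW\otimes\Lambda'$ has a finite filtration with graded pieces $\OO^\perf$. On a connected finite \'etale cover $X'$ of $\bar X$ we have $H^0(X',\OO^\perf)=\bar k$, and hence
\begin{equation}\label{eq:H0}
H^0(X',\WW\otimes\Lambda')=\breve O\otimes\Lambda'.
\end{equation}

\begin{lem}\label{lem:free}
The module $\mathcal M=E^\flat\otimes_\Lambda\Lambda'$ becomes free on some connected finite \'etale cover of $\bar X$.
\end{lem}

\begin{proof}
We use induction on the length of $\Lambda'$. A numerically flat bundle on a projective variety over a finite field becomes trivial after a finite \'etale cover and a power of Frobenius (\cite{LS}, \cite[\S2]{DW}). Frobenius is invertible on the perfection, so this settles the case $\Lambda'=\Lambda/\mm$. If $\Lambda/\mm\neq k$, we take a common cover for the finitely many conjugates of $E/\mm E$.

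In general let $J$ be a minimal nonzero ideal of $\Lambda'$, and let $X'$ be a cover on which $\mathcal M/J\mathcal M$ is free. Then $J\mathcal M$ is a finite sum of copies of $\OO^\perf$ on $X'$. The obstructions to lifting a basis are therefore finitely many classes in
$$H^1(X',\OO^\perf)=\varinjlim_{\mathrm{Frob}}H^1(X',\OO)=H^1_\et(X',\F_p)\otimes\bar k.$$
The last equality is Artin--Schreier theory. These classes vanish on a further finite \'etale cover, and a lift of a basis is a basis.
\end{proof}

Let $x,y$ be base points. An \'etale path $\gamma$ is an isomorphism between the fibre functors at their reductions, on finite \'etale covers of $\bar X$.
Take $X'$ as in Lemma \ref{lem:free} and a point $x'\in X'$ over $x$. By \eqref{eq:H0}, the evaluation maps
$$\mathcal M_{x'}\longleftarrow H^0(X',\mathcal M)\longrightarrow\mathcal M_{\gamma(x')}$$
to the fibres are isomorphisms. Their composite does not depend on $(X',x')$, since any two pointed connected covers are dominated by a third. Put $\breve E_x=E_x\widehat\otimes\breve O$. In the limit over $\Lambda'$ we obtain
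$$T_\gamma:\breve E_x\overset\sim\longrightarrow\breve E_y.$$

\begin{proof}[Proof of Theorem \ref{thm:A}]
Over $\Lambda'$, the map $T_\gamma$ depends only on $\gamma(x')$, so it is continuous in $\gamma$. It is multiplicative in $\gamma$ by definition. It is natural for morphisms, tensor products and pull-back of Witt bundles. This gives (1) and (3), and also compatibility with change of $\Lambda$.
In (2), $T_\gamma$ is the composite of the identifications of $E_x$ and of $E_y$ with one fibre of $E^\flat$. By the gluing, this composite is $\epsilon_{y,x}$.
\end{proof}

Since $E^\flat$ is defined on $X_0$, we also have
\begin{equation}\label{eq:Galois}
T_{\tau\gamma}=\tau(T_\gamma)\qquad(\tau\in\Gal(\bar k/k)).
\end{equation}
Loops at $x$ give a continuous representation $\rho_E$ of $\pi_1(\bar X,x)$ on $\breve E_x$.

\begin{lem}\label{lem:rho}
(1). If $E$ is trivial modulo $p^{a+b}$ with $b\geq1$, then $E$ is admissible and $\rho_E\equiv1\bmod p^b$.

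(2). If $E$ is $\pi$-convergent, $E/\mm E$ is a trivial bundle and $H^1_\et(\bar X,\Z/p)=0$, then $\rho_E=1$.
\end{lem}

\begin{proof}
(1). Lift a horizontal basis of $E/p^{a+b}$ locally. By Lemma \ref{lem:Taylor} with $\lambda=p^{a+b}$, $E$ is admissible and the $\epsilon_{j,j'}$ are the identity modulo $p^b$ in these bases. So the bases glue to a global basis of $E^\flat/p^b$.

(2). The bundle $E^\flat/\mm$ is trivial, so $\rho_E\equiv1\bmod\mm$ and its image is a pro-$p$ group. By assumption $\pi_1(\bar X)$ has no nontrivial pro-$p$ quotient.
\end{proof}

\begin{eg}
A continuous representation of $\pi_1(X_0)$ over $O$ defines a unit-root crystal $E$ \cite[\S4.1]{Ka73}, which becomes trivial modulo any $p^n$ on a finite \'etale cover. The argument of Lemma \ref{lem:rho}(1), applied on these covers, shows that $E$ is admissible and that $\rho_E$ is the restriction of the given representation to $\pi_1(\bar X)$. So the dependence on $\gamma$ in Theorem \ref{thm:A} is real.
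\end{eg}

\subsection{Small divisors}\label{sub:small}
This subsection determines how $T_{F^n\gamma}$ varies with $n$.
A {\it Weil number of positive weight} is an algebraic integer whose complex absolute values all equal $q^{i/2}$, for some $i\geq1$.

\begin{defn}
Let $H$ be a $p$-adically complete flat $O$-module. A sequence $(a_n)_{n\geq0}$ in $H$ is a {\it Weil sequence} if, for some finite extension $L/K$,
$$a_n=c_1+\sum_\lambda c_\lambda\lambda^n\qquad(n\geq0),$$
where $\lambda$ runs over the Weil numbers of positive weight in $O_L$, the coefficients lie in $H\otimes O_L$, and $c_\lambda\to0$. We call $c_1$ its {\it constant term}.
\end{defn}

\begin{lem}\label{lem:const}
The constant term is well defined. It is invariant under the shift $n\mapsto n+1$, and it commutes with $O$-linear and $O$-bilinear maps.
\end{lem}

\begin{proof}
Suppose that $\sum c_\lambda\lambda^n=0$ for all $n$, where $\lambda=1$ is now included. Then $\sum c_\lambda Q(\lambda)=0$ for every polynomial $Q$. By Kaplansky's theorem \cite[\S43]{Sc}, polynomials are uniformly dense among continuous functions $O_L\to L$. So the same holds for every continuous $Q$. Taking the characteristic functions of smaller and smaller balls around $1$, we get $c_1=0$.
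The other claims follow, because a product of Weil numbers of positive weight is again one.
\end{proof}

Let $C$ be a smooth projective geometrically connected curve over $k$, and $x,y\in C(k)$. Let $G$ be the maximal pro-$p$ quotient of $\pi_1(\bar C,x)$, and $P$ the right $G$-torsor of pro-$p$ paths from $x$ to $y$. The Frobenius $F$ acts on both. We use three known facts.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $G$ is a free pro-$p$ group on finitely many generators $\xi_1,\dots,\xi_m$ \cite{Sh}.
\item $G^{\mathrm{ab}}$ is the Tate module $\varprojlim J[p^n](\bar k)$ of the Jacobian $J$ of $C$. Hence, by Weil, $F$ is semisimple on $G^{\mathrm{ab}}\otimes\Q_p$. Its eigenvalues $\alpha_1,\dots,\alpha_m$ are $p$-adic units, and they are algebraic integers with all complex absolute values $q^{1/2}$.
\item By Yu's theorem \cite{Yu}, there is $\kappa>0$ such that
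\begin{equation}\label{eq:Yu}
v(\alpha_1^{n_1}\cdots\alpha_m^{n_m}-1)\leq\kappa\log(2+\|n\|)
\end{equation}
for all $n\in\Z^m$ with $\alpha_1^{n_1}\cdots\alpha_m^{n_m}\neq1$. Here $\|n\|$ is the $\ell^1$-norm.
\end{enumerate}

\begin{prop}\label{prop:Weil}
There is an integer $b\geq1$, depending only on $C$, with the following property.
Let $M,M'$ be free modules of finite rank over $\Lambda\widehat\otimes\breve O$, and $\rho$ a continuous representation of $G$ on $M$ with $\rho\equiv1\bmod p^b$.
Let $T:P\to H=\Hom(M,M')$ satisfy $T(\gamma\xi)=T(\gamma)\rho(\xi)$ for $\xi\in G$.
Then $(T(F^n\gamma))_n$ is a Weil sequence for each $\gamma\in P$, and its constant term is independent of $\gamma$.
\end{prop}

\begin{proof}
Since $C(k)$ is finite, we may fix $x$ and $y$. Let $L$ contain $K$ and the $\alpha_i$.

{\it Step 1: a triangular form.}
By (a), $O_L[[G]]$ is the ring of noncommutative power series in the $Z_i=\xi_i-1$. Fix $\gamma_0\in P$ and write $F\gamma_0=\gamma_0\delta$ with $\delta\in G$.
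By (b), the $L$-span of the $Z_i$ has a basis $S_1,\dots,S_m$ with $F(S_i)=\alpha_iS_i+(\text{terms of degree}\geq2)$.

Choose $h_0\geq0$ such that $p^{h_0}$ clears the denominators of this change of basis and of its inverse. The coefficients of degree $l$ in $F(S_i)$ then have valuation at least $-h_0(l+1)$. Replacing each $S_i$ by $p^{-3h_0}S_i$ multiplies them by $p^{3h_0(l-1)}$.
So we may assume that the $F(S_i)$ and all elements of $G$ have integral coefficients as series in the $S_i$. Fix $h\geq0$ with $p^hS_i\in\sum_jO_LZ_j$ for all $i$.

For a word $w$ in $S_1,\dots,S_m$, let $|w|$ be its length and $n(w)\in\Z^m$ its multidegree. Put $\alpha^w=\prod\alpha_i^{n_i(w)}$ and $\beta_w=\gamma_0w$. On the space $\prod_wL\beta_w$, which contains $P$, we have
$$F\beta_w=\gamma_0\,\delta\,F(w)=\alpha^w\beta_w+\sum_{|w'|>|w|}F_{w'w}\beta_{w'},\qquad F_{w'w}\in O_L.$$
If $F_{w'w}\neq0$, then $w'$ arises from $w$ by adding a prefix and replacing some letters by words of length $l\geq2$. One such replacement increases the length by $l-1$, and changes the multidegree by a vector of norm at most $l+1\leq3(l-1)$. Therefore
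\begin{equation}\label{eq:local}
\|n(w')-n(w)\|\leq3(|w'|-|w|).
\end{equation}
By (b), words of different lengths have different values $\alpha^w$.

{\it Step 2: small divisors are rare.}
Call $w_0,\dots,w_r$ a {\it chain} if the lengths increase strictly and $F_{w_{i+1}w_i}\neq0$ for all $i$. Put $N=|w_r|-|w_0|$. We claim that
\begin{equation}\label{eq:chain}
\sum_{i=1}^rv(\alpha^{w_i}-\alpha^{w_0})\leq\kappa'N
\end{equation}
for an integer $\kappa'$ depending only on $\kappa$.

For an integer $\nu\geq0$, consider the indices $i\geq0$ with $v(\alpha^{w_i}-\alpha^{w_0})\geq\nu$. They include $i=0$. If $i<i'$ are two of them, then $\alpha^{w_{i'}}/\alpha^{w_i}$ differs from $1$ and is congruent to $1$ modulo $p^\nu$. Put $\Delta=|w_{i'}|-|w_i|\geq1$. By \eqref{eq:Yu} and \eqref{eq:local},
$$\nu\leq\kappa\log(2+3\Delta)\leq\kappa\log(5\Delta).$$
So at most $5N\exp(-\nu/\kappa)$ of these indices are positive. Summing over $\nu\geq0$ gives \eqref{eq:chain}.

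{\it Step 3: eigenvectors.}
For each $w$ there is a unique vector $\theta_w=\beta_w+\sum_{|w'|>|w|}V_{w'w}\beta_{w'}$ with $F\theta_w=\alpha^w\theta_w$. Solving the triangular system gives
$$V_{w'w}=\sum_{w=w_0,\dots,w_r=w'}\ \prod_{i=1}^r\frac{F_{w_iw_{i-1}}}{\alpha^{w_0}-\alpha^{w_i}},$$
where the sum is over chains. Hence $v(V_{w'w})\geq-\kappa'(|w'|-|w|)$ by \eqref{eq:chain}. The inverse of a unitriangular matrix with these bounds satisfies the same bounds.
A path $\gamma\in P$ has integral coordinates in the $\beta_w$, and its coordinate at the empty word $\emptyset$ is $1$. So there are $c_w\in L$ with $v(c_w)\geq-\kappa'|w|$ such that
\begin{equation}\label{eq:expansion}
F^n\gamma=\theta_\emptyset+\sum_{w\neq\emptyset}(\alpha^w)^nc_w\theta_w\qquad(n\geq0).
\end{equation}

{\it Step 4: evaluation.}
Put $b=h+\kappa'+1$. Substituting $\rho(\xi_i)-1$ for $Z_i$ defines
$T(\beta_w)=T(\gamma_0)\rho(w)$, which lies in $p^{(\kappa'+1)|w|}H\otimes O_L$.
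We may therefore apply $T$ termwise to any series $\sum a_w\beta_w$ with $v(a_w)\geq-\kappa'|w|$. On $P$ this gives back the given map, by continuity of $\rho$.
Each $c_w\theta_w$ is such a series, and it involves only words of length at least $|w|$. Hence $T(c_w\theta_w)\in p^{|w|}H\otimes O_L$.
Applying $T$ to \eqref{eq:expansion}, we obtain a Weil sequence with constant term $T(\theta_\emptyset)$.
\end{proof}

\subsection{The canonical transport}\label{sub:can}
This subsection proves Theorem \ref{thm:B}, for all coefficient rings and all base points.

By Poonen's Bertini theorem \cite[\S3]{Po}, successive smooth hypersurface sections of $X_0$ yield a smooth geometrically connected curve $C\subset X_0$ which contains $X_0(k)$. By the Lefschetz theorem, $\pi_1(\bar C)\to\pi_1(\bar X)$ is surjective. So every path between base points comes from $\bar C$.
Take $b$ from Proposition \ref{prop:Weil} and put $c=a+b$.

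Call an admissible connection $E$ {\it small} if $\rho_E\equiv1\bmod p^b$. Small connections are stable under tensor products, $F^*$ and change of $\Lambda$. By Lemma \ref{lem:rho}(1), they include all connections which are trivial modulo $p^c$.
If $E$ is small, then $\rho_E$ has pro-$p$ image, so Proposition \ref{prop:Weil} applies to $\gamma\mapsto T_\gamma$.

\begin{defn}
For a small connection $E$, the {\it canonical transport} $T_{xy}$ is the constant term of the Weil sequence $(T_{F^n\gamma})_n$, where $\gamma$ is any \'etale path from $x$ to $y$ on $\bar X$.
\end{defn}

The sequence does not involve $C$, so $T_{xy}$ does not depend on that choice.

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1). A priori $T_{xy}$ lies in $\Hom(\breve E_x,\breve E_y)\otimes O_L$, and we may take $L/K$ Galois. The group $\Gal(L/K)$ fixes the sequence and permutes the Weil numbers, so it fixes $T_{xy}$.
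An element $\tau\in\Gal(\bar k/k)$ commutes with $F$. By \eqref{eq:Galois} it carries the sequence of $\gamma$ to that of $\tau\gamma$, so it also fixes $T_{xy}$. Hence $T_{xy}\in\Hom_\Lambda(E_x,E_y)$.

By Lemma \ref{lem:const}, each compatibility of $T_\gamma$ passes to the constant term; for pull-back this holds whenever both sides are defined. In particular
$$T_{yz}T_{xy}=T_{xz},\qquad T_{xy}(F^*E)=T_{xy}(E).$$
The trivial path is fixed by $F$ and gives a constant sequence. So $T_{xy}$ is the power series solution within a residue disk, and $T_{xx}=1$. It follows that $T_{xy}$ is invertible.

(2). By Lemma \ref{lem:model}, every unipotent $V$ has a small model over $O$. A morphism of unipotent connections preserves given models after multiplication by a power of $p$. Hence $T_{xy}:V_x\to V_y$ is independent of the model and natural in $V$. It is compatible with tensor products and with $F^*$. By Proposition \ref{prop:Besser} it is the Coleman--Besser transport.

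The same holds for a small $\Lambda$-connection $E$, if $\Lambda$ is finite over $O$ and $E[1/p]$ is unipotent over $K$. To see this, choose a small $O$-model $E_0\subset E$ of $E[1/p]$ and apply naturality to $E_0\otimes\Lambda\to E$.

(3). The connection $d-sp^c\Theta$ over $\Lambda=O[[s]]$ is small. Its transport is a matrix over $O[[s]]$. By (2), its reduction modulo $s^N$ is $\sum_{n<N}(sp^c)^n\int_x^y\Theta^n$, for every $N$. So all the matrices $p^{cn}\int_x^y\Theta^n$ are integral. Specializing $s$ to elements of $\pi O$ gives the formula.
On a curve, apply the bound to the matrix of size $n+1$ with $\omega_1,\dots,\omega_n$ just above the diagonal and zeros elsewhere.

(4). Here $a=0$. Take a finite extension $L/K$ and $\lambda\in L$ with $-\eta<v(\lambda)<0$. By Lemmas \ref{lem:Taylor} and \ref{lem:rho}(2), the connection $d-s\lambda\Theta$ over $O_L[[s]]$ is admissible and has $\rho_E=1$. So it is small, and $T_{xy}=T_\gamma$ for all $\gamma$.
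As in (3), the matrices $\lambda^n\int_x^y\Theta^n$ are integral. Letting $v(\lambda)$ tend to $-\eta$ gives the bound. The specialization $s=1/\lambda$ gives the last claim.
\end{proof}

\begin{eg}
Let $p$ be odd, $X=\PP^1_{\Z_p}$ and $D=\{0,1,\infty\}$. For $\mathsf a,\mathsf b,\mathsf c\in\Z_p$ put
$$\Theta=\begin{pmatrix}0&\mathsf b\\0&1-\mathsf c\end{pmatrix}\frac{dz}z+\begin{pmatrix}0&0\\\mathsf a&\mathsf a+\mathsf b+1-\mathsf c\end{pmatrix}\frac{dz}{1-z}.$$
The fundamental solution of the $p$-adic KZ equation is the Frobenius-invariant path from the tangential base point at $0$ \cite[\S2]{F07}. So, by Theorem \ref{thm:B}(4), the $(1,1)$-entry of the transport from that base point to $z\in U(\Z_p)$ is the $p$-adic hypergeometric function of \cite{F22}.
\end{eg}

\subsection{Local behavior on an annulus}\label{sub:annulus}
We now show that a single logarithmic term on an annulus destroys the exponential bound. In the rest of the paper we enlarge $K$ freely, and $|i|_\infty$ is the real absolute value of an integer $i$.

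\begin{lem}\label{lem:moment}
Let $d_i\in K$ for $i\in\Z\setminus\{0\}$. Suppose that, for some $A>0$,
$$|d_i|\leq Ap^{-8|i|_\infty}\ \text{ for all }i,\qquad\Bigl|\sum_id_i\,i^{-j}\Bigr|\leq A\ \text{ for all }j\geq0.$$
Then $d_i=0$ whenever $p^3$ divides $i$.
\end{lem}

\begin{proof}
Fix $i_0$ with $\nu=v(i_0)\geq3$. For an integer $J\geq|i_0|_\infty$ put
$$S=\{i\neq0:|i|_\infty\leq J(1+v(i))\},\qquad Q(z)=\prod_{i\in S\setminus\{i_0\}}(1-iz).$$
We have $\#S\leq\sum_{l\geq0}2J(1+l)p^{-l}\leq8J$. Since $Q\in\Z[z]$, the hypothesis gives $|\sum_id_iQ(1/i)|\leq A$.
For $i\notin S$ we have $|d_iQ(1/i)|\leq Ap^{-8J(1+v(i))}p^{8Jv(i)}\leq A$. The terms with $i\in S\setminus\{i_0\}$ vanish. Therefore $|d_{i_0}Q(1/i_0)|\leq A$.

Now consider $v(Q(1/i_0))=\sum v(1-i/i_0)$.
At least $J$ elements of $S$ are prime to $p$, and each contributes $-\nu\leq-3$. The other elements with $v(i)\neq\nu$ contribute at most $0$.
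For the elements with $v(i)=\nu$, the integers $i/p^\nu$ lie in $[-J/2,J/2]$, because $(1+\nu)p^{-\nu}\leq\frac12$. The product of their differences from $i_0/p^\nu$ divides $J!$, so together they contribute at most $v(J!)\leq J$.
Hence $v(Q(1/i_0))\leq-2J$ and $|d_{i_0}|\leq Ap^{-2J}$. Let $J\to\infty$.
\end{proof}

Let $\An$ be an open annulus with coordinate $t$, and let $\Res$ denote the coefficient of $dt/t$. Iterated integrals of analytic forms along paths in $\An$ are computed termwise in $\OO(\An)[\log t]$.
By the shuffle formula, a product of iterated integrals from $x$ of lengths $n$ and $n'$ is a sum of iterated integrals of length $n+n'$.
So, for given forms $\omega_1,\dots,\omega_g$, the constants and the iterated integrals span an algebra $\mathcal B\subset\OO(\An)[\log t]$. It does not depend on $x$.

\begin{prop}\label{prop:annulus}
Let $\omega_1,\dots,\omega_g$ be linearly independent analytic forms on $\An$, with $g\geq2$. Suppose that $\mathcal B\not\subset\OO(\An)$. Then there are $x,y\in\An(\bar K)$ for which no bound $|\int_x^y\omega_{i_1}\cdots\omega_{i_n}|\leq C^n$ holds.
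\end{prop}

\begin{proof}
Since $g\geq2$, some nonzero combination of the $\omega_i$ has residue zero. Let $f$ be its primitive whose Laurent series has no constant term. Choose a circle in $\An$ on which one monomial of $f$ strictly dominates the others. After rescaling $t$ and $f$, the circle is $|t|=1$, and on it
$$f=t^m(1+f_0),\qquad m\neq0,\qquad\sup|f_0|<1.$$
Let $\zeta$ be a root of unity of order prime to $p$ with $\zeta^m\neq1$. Let $x$ and $y$ be the points $t=1$ and $t=\zeta$, and suppose that a bound $C^n$ holds for them.

Take a shortest iterated integral from $x$ which is not in $\OO(\An)$. Its differential is analytic. Dividing by the residue, we obtain
$$\ell=\log t+h,\qquad h\in\OO(\An).$$
For $M\geq0$ consider the formal power series
$$I_M(s)=\sum_{j\geq0}\frac{s^j}{j!}\int_x^yf^M\ell^j\,d\ell.$$
By the shuffle formula and the ultrametric inequality, the $j$-th integral is bounded by $A_MC_0^j$, where $C_0$ is independent of $M$. So the radius of convergence of $I_M$ has a positive lower bound independent of $M$.

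Fix a closed annulus $p^{-\varepsilon}\leq|t|\leq p^\varepsilon$ in $\An$. Choose a power $N$ of $p$, independent of $M$, with three properties: $\varepsilon N\geq8$; $|Nh|<p^{-1/(p-1)}$ on this annulus; and every $I_M$ converges on the disk $|s|\leq|N|$. Write
$$f^M\exp(sh)\,d\ell=\sum_{n\in\Z}a_n(s)\,t^n\frac{dt}t.$$
Each $a_n$ is analytic on this disk, with supremum norm $\|a_n\|=O(p^{-\varepsilon|n|_\infty})$ for fixed $M$.

For $n\neq0$, a primitive of $t^n\exp(s\log t)\,dt/t$ is $t^n\exp(s\log t)/(n+s)$, expanded in powers of $s$. Since $\log t$ vanishes at $x$ and at $y$, the term $n=0$ contributes nothing, and
$$I_M(s)=\sum_{n\neq0}(\zeta^n-1)\frac{a_n(s)}{n+s}.$$
This sum converges coefficientwise in $K[[s]]$, because $|1/n|\leq|n|_\infty$.

If $N\nmid n$, then $a_n(s)/(n+s)$ is analytic on the disk, with norm at most $\|a_n\|/|N|$. If $N\mid n$, the same is true of $(a_n(s)-a_n(-n))/(n+s)$. Subtracting these terms, we find that the formal power series
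$$\sum_{i\neq0}\frac{d_i}{Ni+s}=\frac1N\sum_{j\geq0}\Bigl(-\frac sN\Bigr)^j\sum_{i\neq0}d_i\,i^{-j-1},\qquad d_i=(\zeta^{Ni}-1)\,a_{Ni}(-Ni),$$
converges on $|s|\leq|N|$. So the sums $\sum_id_ii^{-j}$ are bounded, and Lemma \ref{lem:moment} applies. It shows that $(\zeta^n-1)a_n(-n)=0$ for all $M$ and all nonzero multiples $n$ of $p^3N$.

Now let $M$ be a large power of $p$ and $n=mM$. Then $\zeta^n\neq1$, so
$$0=a_n(-n)=\Res\bigl((1+f_0)^M\exp(-mMh)\,d\ell\bigr).$$
As $M\to\infty$ through powers of $p$, the function in front of $d\ell$ tends to $1$ uniformly on the circle. The right side therefore tends to $\Res d\ell=1$, a contradiction.
\end{proof}

\subsection{Criterion for good reduction}\label{sub:criterion}
It remains to find a logarithmic term at every node.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Assume (1). After enlarging $K$, the curve $Y$ has a smooth model $X$ with $x,y\in X(O)$, and the integrals are Coleman's. After scaling the $\omega_i$, (2) follows from Theorem \ref{thm:B}(3) with $D=\emptyset$.

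Assume that (1) fails. Then the stable reduction of $Y$ has a node, whose formal fibre is an open annulus $\An$. By Proposition \ref{prop:annulus}, it suffices to show that $\mathcal B\not\subset\OO(\An)$. Suppose the contrary. Since $\int f\omega$ lies in $\mathcal B$ whenever $f$ does, we then have
\begin{equation}\label{eq:res}
\Res(f\omega)=0\qquad\text{for all }f\in\mathcal B\text{ and }\omega\in H^0(Y,\Omega^1).
\end{equation}

If the node does not disconnect the reduction, it lies on a cycle of the dual graph. So some section of the dualizing sheaf has nonzero residue there. This section lifts to the stable model, and the lift has nonzero residue on $\An$. This contradicts \eqref{eq:res}.

If the node disconnects the reduction, then $Y=W_1\cup W_2$, where $W_1$ and $W_2$ are wide open curves whose only end is $W_1\cap W_2=\An$. Gluing a disk to $W_i$ gives a complete curve of genus $g_i$. We have $g_1+g_2=g$, and $g_i\geq1$ by stability.
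By \cite[\S4]{Co89}, $H^1_\dR(W_i)$ is the de Rham cohomology of that complete curve, and the cup product is $(\omega,\omega')\mapsto\pm\Res(\omega'\int\omega)$.
By \eqref{eq:res}, the image of $H^0(Y,\Omega^1)$ in $H^1_\dR(W_i)$ is isotropic. Its dimension is therefore at most $g_i<g$.

Hence there is a nonconstant analytic function $f_i$ on $W_i$ with $df_i\in H^0(Y,\Omega^1)$. We normalize it to vanish at some point of $W_i\setminus\An$. The restrictions of $f_1$ and $f_2$ to $\An$ lie in $\mathcal B$.

Choose $t$ so that $W_1\setminus\An$ lies on the side where $|t|$ is small. Take a circle in $\An$ on which $f_1f_2$ has no zero. There $f_1$ and $f_2$ have strictly dominant monomials, say of exponents $m_1$ and $-m_2$. By the residue theorem for $df_i/f_i$, the integer $m_i$ is the number of zeros of $f_i$ on its own side of the circle. So $m_1,m_2\geq1$.

The dominant monomial of $u=f_1^{m_2}f_2^{m_1}$ is a constant. By the geometric series, $1/u$ is a uniform limit on the circle of polynomials in $u$. The residue is continuous for this convergence, so \eqref{eq:res} gives
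$$m_1=\Res\frac{df_1}{f_1}=\Res\bigl(u^{-1}f_1^{m_2-1}f_2^{m_1}\,df_1\bigr)=0,$$
a contradiction.
\end{proof}

\begin{rem}
The other hypotheses of Theorems \ref{thm:A} and \ref{thm:B} cannot simply be dropped either. Let $p$ be odd and $n=p^r$ with $r\geq1$.

(i). The bound of Theorem \ref{thm:B}(3) fails for end points in the residue disks of $D$. The iterated integral $\mathrm{Li}_n(p)=\sum_ip^i/i^n$ has valuation $n(1-r)$, attained only by the term $i=n$.

(ii). It also fails for poles of higher order. We have
$$\int_1^{-1}\Bigl(\frac{dz}z\Bigr)^n(dz)^n=\frac1{n!}\sum_{i=1}^n\binom ni(-1)^{n-i}\frac{(-1)^i-1}{i^n},$$
which has valuation $-rn-v(n!)$.

(iii). Theorem \ref{thm:A} fails without a condition on the reduction of the bundle. Suppose that $E$ has a transport as in that theorem, and a Frobenius structure $\Phi:F^*E[1/p]\simeq E[1/p]$. Then $\Phi_y^jT_{F^j\gamma}=T_\gamma\Phi_x^j$ for all $j$. Taking norms of exterior powers shows that $\Phi_x$ and $\Phi_y$ have the same slopes. This is false for the Gauss--Manin connection of a family of elliptic curves with both ordinary and supersingular fibres.
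\end{rem}

\begin{rem}
In the singular disks, where termwise summation fails as in (i), Furusho \cite{F22} defines his function by the classical local series. We do not know whether the divergent series of Theorem \ref{thm:C} have a canonical resummation of a similar kind.
\end{rem}

\end{document}
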